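# On the Tangent $K+P$ Problem for a Multilevel Quantum System: The Cut Locus of Free Step-Two Groups in Every Rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all minimizers of the nilpotent approximation of the $K+P$ problem for a quantum system in which one level is coupled to $k$ others. With real controls this is the Gaveau–Brockett problem on the free step-two Carnot group of rank $k$. For every $k$, and for both real and complex controls, a geodesic is optimal exactly up to the first positive zero of an explicit determinant. In particular the cut locus is the set proposed by Rizzi and Serres, which answers their question in every rank. As a corollary, optimality implies resonance for every real target outside the cut locus.

## 1. Introduction

### 1.1 Physical context

Boscain, Chambrion and Gauthier [4] solved the minimum-energy population transfer in a three-level system by lifting it to a $K+P$ problem on a Lie group. The geodesics of such a problem are explicit, and the difficulty is to decide which of them are optimal. In [4] this was done for one target, by comparing lengths. The question for all targets is the question of the cut locus.

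Consider $k+1$ levels, one of which is coupled by lasers to each of the others. After the drift is removed, the evolution operator satisfies
$$\dot g=\begin{pmatrix}0&-u^*\\ u&0\end{pmatrix}g,\qquad u(t)\in\mathbb F^k .$$
Here $\mathbb F=\mathbb R$ describes lasers in resonance and $\mathbb F=\mathbb C$ describes arbitrary lasers. The system of [4] is the case $k=2$. For a weak pulse $\varepsilon u$, the Magnus expansion gives
$$\log g=\begin{pmatrix}-\varepsilon^2\operatorname{tr}Y&-\varepsilon x^*\\ \varepsilon x&\varepsilon^2Y\end{pmatrix}+O(\varepsilon^3),$$
where
$$\dot x=u,\qquad \dot Y=\tfrac12(xu^*-ux^*),\qquad x(0)=0,\quad Y(0)=0. \tag{1}$$
The matrix $Y$ lies in $\mathfrak k=so(k)$ or $u(k)$. System (1) is the nilpotent approximation [3] of the $K+P$ problem. It gives the leading order of the cost of gates near the identity.

**Problem.** *Given $(x,Y)\in\mathbb F^k\oplus\mathfrak k$, find the controls that steer (1) to $(x,Y)$ with least length $\int|u|\,dt$, or equivalently with least energy in a fixed time.*

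The candidates are the *geodesics*, whose controls are
$$u(t)=e^{t\Omega}u_0,\qquad \Omega\in\mathfrak k,\quad |u_0|=1. \tag{2}$$
The *cut time* $t_{\rm cut}$ of a geodesic $\gamma$ is the supremum of the $T$ for which $\gamma|_{[0,T]}$ is minimizing. The *cut locus* is the set of the points $\gamma(t_{\rm cut})$ with $t_{\rm cut}<\infty$.

For $\mathbb F=\mathbb R$ the problem goes back to Gaveau [10] and Brockett [7], who treated the targets with $x=0$. Later work includes the following.

- The case $k=2$ is the Heisenberg group. The cut locus for $k=3$ was found by Myasnichenko [16] and by Montanari and Morbidelli [14].
- Rizzi and Serres [17] disproved the conjectures made in those works for $k\ge4$. They exhibited a larger set of cut points and asked whether it is the whole cut locus.
- Montanari and Morbidelli [15] studied conjugate points and upper bounds for the cut time when $k=4$, leaving this question open.
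- Li and Zhang [13] gave a variational formula for the distance on all step-two groups. It does not identify the cut locus with the Rizzi–Serres set.

The Rizzi–Serres set can be written as
$$\mathcal C=\{(x,Y):\ Y\text{ has an eigenvector in }\mathbb C^k\text{, with nonzero eigenvalue, orthogonal to }x\}.$$

**Theorem 1 (Main Result).** *Let $k\ge1$ and let $\mathbb F=\mathbb R$ or $\mathbb C$.*

1. *Let $\gamma=(x,Y)$ be a geodesic. Let $E$ be the span of the values of its control, and let $r=\dim_{\mathbb F}E$. Then $t_{\rm cut}$ is the first positive zero of*
$$\delta(t)=\det\big(x(t),\,Y(t)x(t),\dots,Y(t)^{r-1}x(t)\big),$$
*where the determinant is taken in a basis of $E$. If there is no such zero, then $t_{\rm cut}=\infty$.*
2. *The cut locus is $\mathcal C$.*
3. *Every point outside $\mathcal C$ is reached by exactly one minimizer.*

By (1) and (2), $\delta$ is a polynomial in $t$ and in finitely many exponentials. So the theorem lists all minimizers in terms of elementary functions. For $\mathbb F=\mathbb R$ and $k\geq 2$, it follows with [17] that the cut locus is semialgebraic of codimension two.

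**Corollary 1 (Optimality implies resonance).** *For a real target, complex controls give the same minimal cost as real ones. If the target is not in $\mathcal C$, the optimal complex control is real.*

**Remark 1.** The resonance theorems of [4, 5] concern transfers of populations. Corollary 1 concerns all real targets of the tangent problem. We do not treat the $K+P$ problem on the compact group itself; see [2, 6, 8] for results on that problem.

### 1.2 A crucial fact

Every orthogonal or unitary matrix $M$ acts isometrically by $(x,Y)\mapsto(Mx,MYM^*)$. Put
$$\operatorname{Kr}(x,Y)=\operatorname{span}(x,Yx,Y^2x,\dots),$$
and call $(x,Y)$ *cyclic* if this space is $\mathbb F^k$. A symmetry that fixes $(x,Y)$ is the identity on $\operatorname{Kr}(x,Y)$, so a cyclic point has trivial stabilizer.

The orthogonal complement of $\operatorname{Kr}(x,Y)$ is $Y$-invariant. Therefore
$$(x,Y)\in\mathcal C\iff Y\big(\operatorname{Kr}(x,Y)^\perp\big)\ne0\iff \operatorname{ran}Y\not\subset\operatorname{Kr}(x,Y). \tag{3}$$
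When (3) holds, take $M=-1$ on $Y(\operatorname{Kr}^\perp)$ and $M=1$ on the orthogonal complement of this space. Then $M\neq1$, $M$ fixes $(x,Y)$, and $M$ is the identity on $\ker Y$. Conversely, the existence of an $M$ with these three properties implies (3). This is the definition of $\mathcal C$ used in [17].

Theorem 1 therefore says that optimality is lost only through symmetry. The same phenomenon was shown for the $K+P$ problem on $SU(2)$ in [8], by a curvature argument.

### 1.3 The problem upstairs and downstairs

We replace curves by polygons with $N$ sides. Upstairs, the unknown is the polygon. Downstairs, it is the Gram matrix of the sides, from which the symmetry group has disappeared.

The Gram matrices of optimal polygons are Toeplitz, and half of the second-order conditions define a convex cone of Toeplitz matrices. We show that the interior of this cone maps diffeomorphically onto the space of targets modulo symmetry. Global optimality follows, and it passes to the limit $N\to\infty$.

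The use of a distinguished component of Toeplitz matrices together with a topological argument comes from Landau's work on the Toeplitz inverse eigenvalue problem [12]. Our cone is of the kind that occurs in the hyperbolicity of secant varieties studied by Kummer and Sinn [11]. We use no result from either paper. The main step is Proposition 1, a convexity argument in the spirit of Stieltjes' electrostatics for zeros of polynomials.

### 1.4 Contents of the paper

Section 2 collects elementary facts on minimizers. Section 3 sets up the problem for polygons, and Section 4 solves it. Section 5 proves Theorem 1 and Corollary 1. Appendices A and B contain the algebra used in Proposition 1.

## 2. The Tangent $\mathfrak k\oplus\mathfrak p$ Problem

System (1) is left-invariant for the product
$$(x,Y)(x',Y')=\big(x+x',\ Y+Y'+\tfrac12(xx'^*-x'x^*)\big).$$
The matrices $ab^*-ba^*$ span $\mathfrak k$, so this is a step-two Carnot group. We use three standard facts [1, 17].

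- Minimizers exist.
- By the Goh condition, every minimizer parametrized by arclength is a geodesic (2), and so is analytic.
- Short arcs of geodesics are minimizing.

If a subspace $E$ contains $x$ and $\operatorname{ran}Y$, then projecting a control onto $E$ preserves the endpoint $(x,Y)$. The projection strictly decreases the length unless the control already takes its values in $E$. In particular, a curve with control in $E$ is minimizing in $E$ if and only if it is minimizing in $\mathbb F^k$.

**Lemma 1.** *Let $\gamma$ be a geodesic that is minimizing on $[0,T]$. Let $(x,Y)=\gamma(T)$, and let $E$ be the span of its control.*

(a) *$E=\mathbb Fx+\operatorname{ran}Y$.*

(b) *If $T<t_{\rm cut}$, then $\gamma$ is the only minimizer to $(x,Y)$.*

(c) *If $(x,Y)\in\mathcal C$, then $T=t_{\rm cut}$.*

**Proof.** (a) The inclusion $\supset$ follows from (1). The other inclusion follows from the projection argument above. By analyticity, the control has the same span on every interval.

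(b) Follow a second minimizer up to time $T$, and then follow $\gamma$ for a short time. The resulting curve is minimizing, hence analytic, hence equal to $\gamma$.

(c) The symmetry $M$ of Section 1.2 maps $\gamma$ to a minimizer with the same endpoint. This minimizer differs from $\gamma$, because $M$ is not the identity on $\operatorname{ran}Y\subset E$. Now apply (b). ∎

Lemma 1(c) is due to Rizzi and Serres. The new part of Theorem 1 is the following converse.

**Theorem 2.** *Let $\gamma$ be a geodesic such that $\gamma(t)$ is cyclic for every $t\in(0,T]$. Then $\gamma$ is minimizing on $[0,T]$.*

## 3. The Problem for Polygons

### 3.1 Polygons and trigonometric polynomials

Fix an **odd** integer $N\ge3$, and put $n=N-1$. A *polygon* is a complex $k\times N$ matrix $U$, whose columns $u_1,\dots,u_N$ are its sides. Let
$$\mathbf 1=(1,\dots,1)^T,\qquad J_{ab}=i\operatorname{sgn}(b-a).$$
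The path that follows these sides ends at $x=U\mathbf 1$ and $Y=\frac12\sum_{a<b}(u_au_b^*-u_bu_a^*)$. It is convenient to use the Hermitian matrix $S=2iY$. So the *endpoint* of $U$ is
$$(x,S)=(U\mathbf 1,\ UJU^*).$$
The *Gram matrix* of $U$ is $K=U^*U$, and its *energy* is $\|U\|^2=\operatorname{tr}K$. If the endpoint is cyclic, then $U$ has rank $k$.

Let $V$ and $V'$ be the spaces of real homogeneous polynomials in two variables $\xi,\eta$, of degrees $n-1$ and $n$ respectively. We restrict them to the circle $(\xi,\eta)=(\cos\vartheta,\sin\vartheta)$. The scalar product is given by the mean over the circle, which we denote by $\oint$. We identify the complexifications of $V'$ and $V$ with $\mathbb C^N$ and $\mathbb C^n$ through the orthonormal bases
$$e_j=e^{i(2j-N-1)\vartheta}\quad(1\le j\le N),\qquad e_j'=e^{i(2j-N)\vartheta}\quad(1\le j\le n).$$
We also write $\xi,\eta:V\to V'$ for the two multiplication operators. Thus
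$$\xi e'_j=\frac{e_{j+1}+e_j}{2},\qquad \eta e'_j=\frac{e_{j+1}-e_j}{2i}.$$
With $\epsilon=(1,-1,\dots,-1,1)^T$, one checks that
$$J\eta=\xi,\qquad \operatorname{ran}\eta=\mathbf 1^\perp,\qquad \ker\xi^*=\ker J=\mathbb C\epsilon,\qquad \mathbf 1^*\epsilon=1. \tag{4}$$
The spectrum of $J$ is symmetric about $0$, since its entries are imaginary.

**Convention.** For operators on $\mathbb C^n$ and $\mathbb C^N$, the words *real* and *transpose* refer from now on to orthonormal bases of the real spaces $V$ and $V'$. Complex conjugation is then the antilinear map $e_j\mapsto e_{N+1-j}$. In this sense $\xi$, $\eta$, $J$ and $\mathbf 1$ are real. The word *Toeplitz* always refers to the basis $(e_j)$.

The operators $\xi\pm i\eta$ are the two shifts $e_j'\mapsto e_{j+1}$ and $e_j'\mapsto e_j$. Hence a Hermitian matrix $K$ satisfies
$$K\text{ is Toeplitz}\iff \eta^*K\xi\text{ is Hermitian}. \tag{5}$$
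A Hermitian Toeplitz matrix is the compression of multiplication by a real function, so it is real. These matrices form a real vector space of dimension $2N-1$.

To such a $K$ we attach four real symmetric $n\times n$ matrices,
$$A=\eta^T\xi,\qquad B=\eta^T\eta,\qquad C=\xi^TK\xi,\qquad D=\xi^TK\eta,$$
and a quadratic form on the space of real **symmetric** $n\times n$ matrices $G$,
$$\mathcal Q_K(G)=\operatorname{tr}(GCGB)-\operatorname{tr}(GDGA).$$
The form $\mathcal Q_K$ depends linearly on $K$.

### 3.2 First and second variations

Let $F$ be an anti-Hermitian $n\times n$ matrix, and let $P=\xi F\eta^*$. By (4), $P\mathbf 1=0$ and $PJ=\xi F\xi^*$ is anti-Hermitian. Therefore $Ue^{tP}$ has the same endpoint as $U$ for all real $t$.

**Lemma 2.** *If $U$ has least energy among the polygons with its endpoint, then $K$ is Toeplitz and $\mathcal Q_K\ge0$.*

**Proof.** We have
$$\|Ue^{tP}\|^2=\operatorname{tr}K+2t\operatorname{Re}\operatorname{tr}(\eta^*K\xi F)+t^2\big[\operatorname{tr}(P^*KP)+\operatorname{Re}\operatorname{tr}(KP^2)\big]+O(t^3).$$
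The linear term vanishes for every anti-Hermitian $F$, so $K$ is Toeplitz by (5). For $F=iG$ with $G$ real symmetric, the bracket equals $\mathcal Q_K(G)$. ∎

**Lemma 3.** *Suppose that $K=U^*U$ is Toeplitz and that the endpoint of $U$ is cyclic. Then the null space of $\mathcal Q_K$ is $\{G:U\xi G=0\}=\{G:CG=0\}$.*

**Proof.** The null space is defined by the equation
$$BGC+CGB=AGD+DGA.$$
If $U\xi G=0$, then $CG=DG=0$, and the equation holds.

Conversely, let $G$ be a solution. Put $P=i\xi G\eta^T$ and $\dot K=P^*K+KP$. The matrix $\dot K$ is Hermitian and purely imaginary, and
$$\eta^*\dot K\xi=i(DGA-BGC).$$
The equation for $G$ says that this last matrix is Hermitian. So $\dot K$ is Toeplitz, hence real, hence zero.

Thus $(UP)^*U+U^*(UP)=0$. Since $U$ is onto, it follows that $UP=XU$ for an anti-Hermitian $k\times k$ matrix $X$. The variation $UP$ preserves the endpoint to first order, so $Xx=0$ and $[X,S]=0$. Cyclicity gives $X=0$. Hence $U\xi G\eta^T=0$, and so $U\xi G=0$. ∎

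## 4. The Toeplitz Form of the Problem

### 4.1 The cone

Let $\mathcal O$ be the set of positive definite Toeplitz matrices $K$ for which $\mathcal Q_K$ is positive definite. It is an open convex cone in the space of Hermitian Toeplitz matrices.

We identify a real $n\times n$ matrix $G$ with its kernel $G(\vartheta,\vartheta')\in V\otimes V$. Then
$$\mathcal Q_I(G)=\tfrac12\oint\!\!\oint\sin^2(\vartheta-\vartheta')\,G(\vartheta,\vartheta')^2 ,$$
so $I\in\mathcal O$. Adding $\varepsilon I$ shows that every Toeplitz $K\ge0$ with $\mathcal Q_K\ge0$ lies in the closure of $\mathcal O$.

For $p\in\mathbb C^n$ we write $A[p]=p^*Ap$, and similarly for other matrices.

**Lemma 4.** (a) *If $K\in\mathcal O$ and $p\in\mathbb C^n\setminus\{0\}$, then*
$$B[p]\,C[p]-A[p]\,D[p]>0. \tag{6}$$

(b) *Let $U$ be an $N\times N$ polygon such that $K=U^*U$ is Toeplitz and $\mathcal Q_K\ge0$. Then $K\in\mathcal O$ if and only if the endpoint of $U$ is cyclic.*

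**Proof.** (a) The left side of (6) equals $\mathcal Q_K(\operatorname{Re}pp^T)+\mathcal Q_K(\operatorname{Im}pp^T)$.

(b) If the endpoint is cyclic, then $U$ is invertible. By Lemma 3, $\mathcal Q_K$ is then nondegenerate, so $K\in\mathcal O$.

Conversely, let $K\in\mathcal O$, and suppose that $S\psi=\tau\psi$ with $\psi\ne0$ and $\psi\perp x$. Then $U^*\psi\perp\mathbf 1$, so $U^*\psi=\eta p$ with $p\ne0$. By (4), $U\xi p=\tau\psi$, and therefore $K\xi p=\tau\eta p$. This gives $C[p]=\tau A[p]$ and $D[p]=\tau B[p]$, which contradicts (6). ∎

### 4.2 The remaining half of the second variation

The definition of $\mathcal O$ involves only the variations $F=iG$ with $G$ symmetric. The next proposition shows that the real antisymmetric variations cannot degenerate inside $\mathcal O$.

**Proposition 1.** *Let $K\in\mathcal O$, and let $F$ be a real antisymmetric matrix such that*
$$BFC+CFB=AFD+DFA. \tag{7}$$
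*Then $F=0$.*

**Proof.** Put $\mu=\eta^T$ and $\nu=\xi^TK$. Then
$$A=\mu\xi,\qquad B=\mu\eta,\qquad C=\nu\xi,\qquad D=\nu\eta.$$
The operator $\mu$ comes from the linear functional $\mu(R)=\oint R\sin\vartheta$ on polynomials of degree $2n-1$, in the sense that $\langle\mu r,q\rangle=\mu(rq)$.

*Step 1: a deformation that preserves symmetry.* Define
$$\Gamma=\eta FA-\xi FB:\ V\to V'.$$
The matrix $\mu\Gamma=BFA-AFB$ is symmetric because $F$ is antisymmetric. The matrix $\nu\Gamma=DFA-CFB$ is symmetric by (7).

*Step 2: a polynomial with real roots.* Let $\Delta$ be the resultant of Appendix A, and put
$$f(t)=\Delta(\xi,\eta+t\Gamma).$$
This is a polynomial with $f(0)\ne0$. Suppose that $f(t)=0$ for some $t\in\mathbb C$. By Lemma 5(a), there is $p\ne0$ such that $\xi p$ and $(\eta+t\Gamma)p$ are linearly dependent. Applying $p^*\mu$ and $p^*\nu$ to this dependence gives
$$\big(B[p]+t\,(\mu\Gamma)[p]\big)\,C[p]-A[p]\,\big(D[p]+t\,(\nu\Gamma)[p]\big)=0.$$
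By Step 1, this is an affine equation in $t$ with real coefficients. Its constant term is nonzero by (6). So $t$ is real.

All roots $t_j$ of $f$ are therefore real, and
$$(\log f)''(0)=-\sum_j t_j^{-2}\le0.$$
Lemma 6 in Appendix B computes the left side. The result is
$$\big((\mu\circ\xi\partial_\eta)\otimes\mu\big)\big[\sin(\vartheta-\vartheta')\,F(\vartheta,\vartheta')^2\big]\le0. \tag{8}$$

*Step 3: the rotated deformation.* Keep $\mu$ and $\nu$ fixed, and replace the pair $(\xi,\eta)$ by $(\eta,-\xi)$. Then $(A,B,C,D)$ becomes $(B,-A,D,-C)$. Conditions (6) and (7) are unchanged, and so is the factor $\eta\xi'-\xi\eta'=\sin(\vartheta-\vartheta')$ in Lemma 6. Steps 1 and 2 therefore apply again. They give (8) with $-\eta\partial_\xi$ in place of $\xi\partial_\eta$.

*Step 4: adding the two inequalities.* We have $\xi\partial_\eta-\eta\partial_\xi=\partial_\vartheta$. Integration by parts gives $\mu(\partial_\vartheta R)=-\oint R\cos\vartheta$. Hence
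$$0\ \ge\ -\oint\!\!\oint\cos\vartheta\,\sin\vartheta'\,\sin(\vartheta-\vartheta')\,F^2=\tfrac12\oint\!\!\oint\sin^2(\vartheta-\vartheta')\,F^2 .$$
The equality follows by exchanging $\vartheta$ and $\vartheta'$ and averaging. So $F=0$. ∎

### 4.3 Sources and targets

Let $\mathcal T$ be the set of pairs $(\tau,x)\in\mathbb R^N\times(0,\infty)^N$ such that
$$\tau_1<\dots<\tau_N,\qquad \tau_{(N+1)/2}=0.$$
It is a convex manifold of dimension $2N-1$.

Let $K\in\mathcal O$. By Lemma 4, the polygon $K^{1/2}$ has a cyclic endpoint. Its matrix $S$ is real symmetric, has simple eigenvalues, and has the signature of $J$. So there is a unique real polygon $U_K:V'\to\mathbb R^N$ with Gram matrix $K$ whose endpoint has the form $(x,\operatorname{diag}\tau)$ with $(\tau,x)\in\mathcal T$. The polygon $U_K$ depends smoothly on $K$. Put
$$\Phi(K)=(\tau,x).$$

**Proposition 2.** *The map $\Phi:\mathcal O\to\mathcal T$ is a diffeomorphism.*

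**Proof.** *The differential is injective.* Suppose that $d\Phi(\dot K)=0$. Write the corresponding derivative of $U_K$ as $U_KP$, with $P$ real. Then
$$P\mathbf 1=0,\qquad PJ+JP^T=0.$$
By (4), the first equation gives $P=Z\eta^T$ for some $Z$. The second then reads $Z\xi^T=-\xi Z^T$. Since $\xi^T$ is onto, $Z=\xi F$ with $F$ antisymmetric.

The matrix $\dot K=P^TK+KP$ is Toeplitz. By (5), the matrix
$$\eta^T\dot K\xi=DFA-BFC$$
is symmetric, and this is equation (7). Proposition 1 gives $F=0$, so $\dot K=0$. Since the dimensions agree, $\Phi$ is a local diffeomorphism.

*The map is proper.* Suppose that $\Phi(K_j)$ converges in $\mathcal T$, and write $U_j=U_{K_j}$. We first show that the $U_j$ are bounded.

If not, a subsequence of $U_j/\|U_j\|$ converges to a nonzero polygon with endpoint $(0,0)$. Its Gram matrix $K$ is Toeplitz and satisfies $K\mathbf 1=0$ and $KJK=0$. A Toeplitz matrix with equal row sums is circulant. So $K$ has an eigenvector $v=\sum_j\omega^je_j$ with nonzero eigenvalue, where $\omega^N=1$ and $\omega\ne1$. Then
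$$0=v^*Jv=iN\,\frac{1+\omega}{1-\omega}.$$
This is impossible, because $N$ is odd.

Hence a subsequence of the $U_j$ converges. The limit has a cyclic endpoint and a Toeplitz Gram matrix $K$ with $\mathcal Q_K\ge0$. By Lemma 4(b), $K\in\mathcal O$.

A proper local diffeomorphism between connected manifolds is a covering. Since $\mathcal T$ is simply connected, $\Phi$ is a diffeomorphism. ∎

### 4.4 Optimal polygons

**Proposition 3.** *Let $U$ and $\tilde U$ be $k\times N$ polygons with the same endpoint, such that $U\xi$ and $\tilde U\xi$ have rank $k$. If $K=U^*U$ is Toeplitz and $\mathcal Q_K\ge0$, then $\|\tilde U\|\ge\|U\|$.*

**Proof.** First let $K\in\mathcal O$. Choose a polygon $U'$ of least energy among the $N\times N$ polygons with the endpoint of $U_K$. It exists, because these polygons form a nonempty closed set.

By Lemmas 2 and 4(b), its Gram matrix $K'$ belongs to $\mathcal O$. The polygons $U'$ and $U_{K'}$ differ by a unitary map of $\mathbb C^N$. Such a map preserves the eigenvalues of $S$ and the moduli of the components of $x$ in an orthonormal eigenbasis. So $\Phi(K')=\Phi(K)$, and Proposition 2 gives $K'=K$.

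Thus $U_K$ has least energy. In particular,
$$\operatorname{tr}(W^*KW)\ge\operatorname{tr}K\qquad\text{whenever}\quad W\mathbf 1=\mathbf 1,\quad WJW^*=J. \tag{9}$$
By continuity, (9) holds on the closure of $\mathcal O$. So it holds for the matrix $K$ in the statement.

It remains to write $\tilde U=UW$ with $W$ as in (9). By (4), $\mathbb C^N=\mathbf 1^\perp\oplus\mathbb C\epsilon$, and the Hermitian form $J$ is nondegenerate on $\mathbf 1^\perp$. Consider the two maps
$$U^*-\epsilon x^*,\qquad \tilde U^*-\epsilon x^*$$
from $\mathbb C^k$ to $\mathbf 1^\perp$. They are injective, because $\xi^*\epsilon=0$ and $U\xi$, $\tilde U\xi$ have rank $k$. Both pull the form $J$ back to $S$.

Witt's theorem [18] states that an isometry between two subspaces of a nondegenerate Hermitian space extends to the whole space. So some $J$-isometry $W^*$ of $\mathbf 1^\perp$ carries the first map to the second. Extend it by $W^*\epsilon=\epsilon$. Then $W$ is as in (9), and $\tilde U=UW$. ∎

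## 5. Optimality of Geodesics

### 5.1 Proof of Theorem 2

Let $u(t)=e^{t\Omega}u_0$ be the control of $\gamma$. Choose $t_0\in(0,T]$ with $t_0\|\Omega\|\le1$. For $t\in[t_0,T]$ and large odd $N$, let $U_t$ be the polygon with sides
$$u_j=\frac tN\,u\Big(\frac{jt}{N}\Big),\qquad j=1,\dots,N.$$
Then $u_{j+1}=Ou_j$ with $O=e^{t\Omega/N}$ unitary. So $K_t=U_t^*U_t$ is Toeplitz.

As $N\to\infty$, the point reached by $U_t$ converges to $\gamma(t)$, uniformly on $[t_0,T]$. For large $N$ it is therefore cyclic for all $t$ in this interval, and $U_t$ has rank $k$.

The first $k$ sides already span $\mathbb C^k$, since $u_{j+1}=Ou_j$. The columns of $U_t\xi$ are $\frac12(1+O)u_j$ for $j\le N-1$, and $1+O$ is invertible for large $N$. Hence $U_t\xi$ has rank $k$.

*Step 1: $\mathcal Q_{K_T}\ge0$.* Put $\Theta=-i(O-1)(O+1)^{-1}$. This matrix is Hermitian, and $U_t\eta=\Theta U_t\xi$. With $R=U_t\xi G\eta^*$, we obtain from (4)
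$$\mathcal Q_{K_t}(G)=\operatorname{tr}(R^*R)-\operatorname{tr}(R^*\Theta RJ).$$
At $t=t_0$ the operator norms satisfy $\|\Theta\|\le\tan(1/2N)<1/N$ and $\|J\|\le N$. So $\mathcal Q_{K_{t_0}}\ge0$.

For every $t\in[t_0,T]$, the real matrix $C=\xi^TK_t\xi$ has rank $k$. By Lemma 3, the null space of $\mathcal Q_{K_t}$ has the constant dimension $\binom{n-k+1}{2}$. A continuous family of quadratic forms with constant nullity has constant signature. Hence $\mathcal Q_{K_T}\ge0$.

*Step 2: a competitor.* Suppose that some curve of length less than $T$ reaches $\gamma(T)$. We claim that there are $L<T$ and an integer $m$ with the following property: for all large $N$, the endpoint of $U_T$ is reached by a polygonal path with at most $m$ sides and length at most $L$.

To see this, approximate the shorter curve by one fixed polygonal path. For large $N$, its endpoint is close to that of $U_T$. Correct the error in $x$ by one short segment. Correct the error in $Y$ by $\dim\mathfrak k$ small closed parallelograms, using a basis of $\mathfrak k$ made of matrices $ab^*-ba^*$. If the initial approximation is close enough, the total length stays below a fixed $L<T$.

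Subdivide the sides of this path into pieces of length at most $\ell=L/(N-m-1)$. At most $N-1$ pieces are needed. Add zero sides to obtain a polygon $\tilde U$ with $N$ sides. For large $N$,
$$\|\tilde U\|^2\le \ell L=\frac{L^2}{N-m-1}<\frac{T^2}{N}=\|U_T\|^2. \tag{10}$$

The polygon $\tilde U$ has rank $k$, since its endpoint is cyclic. If $\xi^*\tilde U^*\psi=0$, then $\tilde U^*\psi$ is a multiple of $\epsilon$ by (4). One side of $\tilde U$ is zero, so this multiple is zero, and $\psi=0$. Thus $\tilde U\xi$ has rank $k$.

Proposition 3 and Step 1 now contradict (10). ∎

### 5.2 Proof of Theorem 1

Let $\gamma$ be a geodesic, and let $E$ and $\delta$ be as in the statement.

Suppose that $\gamma$ is minimizing on $[0,t]$ and that $\delta(t)=0$, with $t>0$. Then $\operatorname{Kr}(\gamma(t))$ is a proper subspace of $E$ containing $x(t)$. By Lemma 1(a), it cannot contain $\operatorname{ran}Y(t)$. So $\gamma(t)\in\mathcal C$ by (3), and $t=t_{\rm cut}$ by Lemma 1(c). In particular, $\delta$ has no zero in $(0,t_{\rm cut})$.

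Now let $t_{\rm cut}$ be finite. By continuity of the distance, $\gamma$ is minimizing on $[0,t_{\rm cut}]$. If $\delta(t_{\rm cut})\ne0$, then $\delta$ has no zero in $(0,T]$ for some $T>t_{\rm cut}$. Theorem 2, applied in $E$, shows that $\gamma$ is minimizing on $[0,T]$, which is a contradiction. So $\delta(t_{\rm cut})=0$. This proves (1).

The two paragraphs together show that every cut point lies in $\mathcal C$. Conversely, every point of $\mathcal C$ is reached by a minimizer, and so is a cut point by Lemma 1(c). This proves (2).

A minimizer that ends outside $\mathcal C$ ends before its cut time. Lemma 1(b) then gives (3). ∎

### 5.3 Proof of Corollary 1

A real geodesic is also a complex geodesic. Its complex span is the complexification of its real span, so $\delta$ is the same function in the two problems. By Theorem 1, the two cut times coincide. A real minimizer is therefore a complex minimizer. Outside $\mathcal C$ it is the only one. ∎

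## Appendix A: The resultant of a pencil

Let $X,Z$ be complex $(n+1)\times n$ matrices. The map
$$G\longmapsto XGZ^T-ZGX^T$$
sends symmetric $n\times n$ matrices to antisymmetric $(n+1)\times(n+1)$ matrices. Both spaces have dimension $n(n+1)/2$. Let $\Delta(X,Z)$ be the determinant of this map in fixed bases. Then
$$\Delta(PXQ,PZQ)=(\det P)^{n}(\det Q)^{n+1}\,\Delta(X,Z). \tag{11}$$

In both appendices, $(\xi,\eta)$ may be any basis of the real linear forms in two variables. The operators $\partial_\xi,\partial_\eta:V'\to V$ are the corresponding partial derivatives.

**Lemma 5.** (a) *We have $\Delta(\xi,\eta)\ne0$. If $\Delta(X,Z)=0$, then $Xp$ and $Zp$ are linearly dependent for some $p\ne0$.*

(b) *The differential of $\log\Delta$ at $(\xi,\eta)$ is*
$$(\dot X,\dot Z)\longmapsto\operatorname{tr}(\partial_\xi\dot X)+\operatorname{tr}(\partial_\eta\dot Z).$$

**Proof.** (a) For the pair $(\xi,\eta)$, the map above multiplies a polynomial $G\in V\otimes V$ by $\xi\eta'-\eta\xi'$, where primes refer to the second factor. So it is injective.

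Now suppose that $\alpha X+\beta Z$ is injective for all $(\alpha,\beta)\ne0$. In Kronecker's canonical form [9, Ch. XII], such a pencil is a direct sum of standard blocks of sizes $(m+1)\times m$, with $m\ge0$. Counting rows and columns shows that there is exactly one block. The pencils of this kind therefore form a single orbit of $GL_{n+1}\times GL_n$. This orbit is open and contains $(\xi,\eta)$. By (11), $\Delta$ does not vanish on it.

(b) Since the orbit is open, it suffices to check the formula on the vectors $(P\xi+\xi Q,\ P\eta+\eta Q)$. By (11), the differential takes the value $n\operatorname{tr}P+(n+1)\operatorname{tr}Q$ on such a vector. The proposed formula gives the same value, by Euler's identities
$$\xi\partial_\xi+\eta\partial_\eta=n\ \text{ on }V',\qquad \partial_\xi\xi+\partial_\eta\eta=n+1\ \text{ on }V.\qquad∎$$

## Appendix B: A second derivative

Let $\mu$ be a real linear functional on homogeneous polynomials of degree $2n-1$. Regard it also as the operator $V'\to V$ defined by $\langle\mu r,q\rangle=\mu(rq)$. Put
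$$A=\mu\xi,\qquad B=\mu\eta,\qquad \mu_*=\mu\circ\xi\partial_\eta .$$

**Lemma 6.** *Let $F$ be real antisymmetric. Put $\Gamma=\eta FA-\xi FB$ and $f(t)=\Delta(\xi,\eta+t\Gamma)$. Then*
$$(\log f)''(0)=(\mu_*\otimes\mu)\big[(\eta\xi'-\xi\eta')\,F^2\big],$$
*where $F^2$ is the square of the polynomial $F\in V\otimes V$.*

**Proof.** Let $P=-\xi F\mu$ and $Q=FA$. Then
$$P\xi+\xi Q=0,\qquad P\eta+\eta Q=\Gamma.$$
The curve $t\mapsto(e^{tP}\xi e^{tQ},\,e^{tP}\eta e^{tQ})$ therefore has velocity $(0,\Gamma)$ and acceleration $(0,P\Gamma+\Gamma Q)$ at $t=0$. By (11), $\log\Delta$ is affine along this curve. Lemma 5(b) then gives
$$(\log f)''(0)=-\operatorname{tr}\big(\partial_\eta(P\Gamma+\Gamma Q)\big).$$
Expanding, we find
$$P\Gamma+\Gamma Q=\eta FAFA-2\xi FBFA+\xi FAFB.$$
On $V$, put $M_1=\partial_\eta\eta=1+\eta\partial_\eta$ and $M_2=\xi\partial_\eta$. By cyclicity of the trace,
$$(\log f)''(0)=2\operatorname{tr}(AM_2\,FBF)-\operatorname{tr}\big((AM_1+BM_2)\,FAF\big).$$

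The matrices $FBF$ and $FAF$ are symmetric. So only the symmetric parts of $2AM_2$ and $AM_1+BM_2$ contribute. By the Leibniz rule, their bilinear forms on $p,q\in V$ are respectively
$$\mu\big(\xi^2\partial_\eta(pq)\big)=\mu_*(\xi pq),\qquad \mu\big(\xi pq+\xi\eta\,\partial_\eta(pq)\big)=\mu_*(\eta pq).$$
Call these two symmetric matrices $A_*$ and $B_*$. Since $F^T=-F$,
$$(\log f)''(0)=\operatorname{tr}(B_*FAF^T)-\operatorname{tr}(A_*FBF^T)=(\mu_*\otimes\mu)\big[(\eta\xi'-\xi\eta')F^2\big].\qquad∎$$
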